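# The Kitaev honeycomb model in a weak magnetic field is gapped

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kitaev's prediction that a weak magnetic field turns the gapless isotropic honeycomb spin model into the gapped chiral phase. On large tori there are three locally indistinguishable ground states, and the gap above them is asymptotic to a positive constant times the product of the three field components. The proof combines a vortex mass obtained from reflection positivity with a quasi-adiabatic renormalization scheme based on operator inequalities.

## 1. Introduction

Realize the honeycomb torus as $\mathbb Z_{2L}\times\mathbb Z_L$ with $L$ even. A site is even if its coordinate sum is even. Each even site is joined to its right, left and upper neighbours by bonds of types $1,2,3$. For a bond $b=jk$ of type $\alpha$ let $K_b=\sigma^\alpha_j\sigma^\alpha_k$, also written $K_{j\alpha}$. We study
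$$H(h)=H_K+hZ,\qquad H_K=-\sum_bK_b,\qquad Z=-\sum_j n\cdot\sigma_j ,$$
where $n$ is a fixed unit vector with $n_1n_2n_3\ne0$.

Kitaev [1] solved $H_K$, which is gapless. He argued by formal third-order perturbation theory that the field acts like a term $\kappa\sim h^3$ in the solvable Hamiltonian
$$H_{J,\kappa}=-\sum_bJ_{\alpha(b)}K_b+\kappa\sum_j\Xi_j,\qquad \Xi_j=i(K_{j1}K_{j2}+K_{j2}K_{j3}+K_{j3}K_{j1}).$$
The fermions of this model have Chern number $\pm1$, and its vortices are Ising anyons. The actual field destroys solvability, because it creates and moves vortices.

**Previous results.**

- For $H(h)$ the gap has been supported by perturbative, variational and numerical arguments [1–3]. To my knowledge there was no proof.
- Lieb's theorem [4] shows that a vortex-free sector minimizes the fermionic energy of $H_K$. It gives no vortex mass.
- Goller–Porta [5] and Bachmann–Goller–Porta [6,7] obtained a vortex mass and a gap for square-lattice $\mathbb Z_2$ gauge theories with conserved fluxes. They note that a uniform vortex mass was unproved for Kitaev's model.
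- The stability theorems for frustration-free systems [8,9] and for free fermions [10,11] start from a gapped Hamiltonian. Renormalization results for nearly massless Dirac fermions [12] have no dynamical gauge field.

Throughout, $\epsilon_L$ denotes a quantity that is $O(L^{-k})$ for every $k$ at fixed $h$. The symbol $o(1)$ refers to $h\to0$, uniformly in $L\ge L_0(h)$.

**Theorem 1.** There is a constant $\mu>0$, defined in (14), such that the following holds for $0<h<h_0(n)$ and all even $L\ge L_0(h)$.

1. The eigenvalues $E_1\le E_2\le\cdots$ of $H(h)$ satisfy
$$E_3-E_1=\epsilon_L,\qquad E_4-E_1=\big(96\sqrt3\,\mu\,|n_1n_2n_3|+o(1)\big)h^3 .$$
2. On the three lowest states, every local observable compresses to a scalar up to $\epsilon_L$.
3. Let $\kappa=16\mu n_1n_2n_3h^3$. There are $J=(1,1,1)+O(h^2)$, a number $E$ and a quasi-local unitary $U$ such that, with $H_0=H_{J,\kappa}-\min\operatorname{spec}H_{J,\kappa}$,
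$$\pm\big(UH(h)U^*-E-H_0\big)\le o(1)H_0+\epsilon_L. \tag{1}$$
4. These statements survive the addition of any finite-range interaction of strength $O(h^\infty)$.

By (1), the segment from $UH(h)U^*$ to $H_0$ is gapped. So $H(h)$ lies in the phase of Kitaev's solvable non-Abelian model. The vortex mass for that model (Proposition 2) is also new. We do not estimate $h_0$, and we treat only the ferromagnetic sign of the exchange.

**Method.** The starting point is the idea of [7]: reflection positivity gives an energy cost proportional to the number of vortices, and quasi-adiabatic flow then controls the ground states. Here the field also generates interactions of order $h^2$, much larger than the gap. We remove them scale by scale (§§6–7), absorbing them into terms bounded by a small multiple of the next effective Hamiltonian. The mass coefficient is computed in §8 and shown to be positive in §9.

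## 2. The solvable model and the vortex mass

We recall the solution in [1]. The plaquette operators $w_p$ commute with each other and with all $K_b$. Put $v_p=(1-w_p)/2$ and $N_v=\sum_pv_p$. The Hilbert space splits into sectors labelled by gauge classes of signs $u=(u_b)$. Each sector is one parity subspace of the Fock space of Majorana operators $c_j$, and there
$$K_{jk}=iu_{jk}c_jc_k\quad(j\text{ even}),\qquad H_{J,\kappa}=\tfrac14\sum(D_u)_{jk}c_jc_k .$$
With $c(f)=\sum f_jc_j$ we have $[H_{J,\kappa},c(f)]=c(D_uf)$. The Fock vacuum has energy $E_u=-\frac14\operatorname{tr}|D_u|$.

Four sectors have no vortices. We call them *flat*. Their one-particle energies are given by
$$\varepsilon(p)^2=4|J_1e^{ip_1}+J_2e^{ip_2}+J_3|^2+16\kappa^2\big(\sin p_1-\sin p_2-\sin(p_1-p_2)\big)^2 .$$
For $J$ near $(1,1,1)$ the first term vanishes at two points $\pm p_*$, and $\varepsilon(p)\ge c\operatorname{dist}(p,\pm p_*)$. The minimum $m$ of $\varepsilon$ is asymptotic to $6\sqrt3|\kappa|$ as $(J,\kappa)\to(1,1,1,0)$.

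For $\kappa\ne0$ and such $J$, exactly three of the four flat vacua have the physical parity (compare [13]). Indeed, at $J=(0,0,1)$ all four do, being the toric-code ground states. Along $J=(s,s,1)$ the fermion gap closes only at $s=\frac12$, $p=(\pi,\pi)$. There the energy of one unpaired mode changes sign, and that momentum belongs to exactly one flat sector.

We often use the following consequence of polynomial approximation.

**(P)** If $f$ is smooth with compactly supported derivative, then $f(D_u/\lambda)$ is within $C_k(\lambda r)^{-k}$ of a polynomial in $D_u$ of degree $r$, independent of $u$.

**Proposition 2.** There is $\Delta\in(0,0.16]$ such that, for $(J,\kappa)$ near $(1,1,1,0)$ and large $L$,
$$E_u\ge E_{u_0}+\Delta\,v(u)$$
for every flat $u_0$ and every $u$ with $v(u)>0$ vortices.

*Proof.* First take $H_K$. Let $A_u$ be the real antisymmetric matrix with $(A_u)_{jk}=u_{jk}$ for $j$ even. Then
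$$E_u=-\frac1\pi\int_0^\infty F_y(u)\,dy,\qquad F_y(u)=\log\det(1+A_u/y). \tag{2}$$

*Reflection positivity for each $y$.* Cut the torus into mirror halves along two rows of vertical bonds. Choose a gauge in which the entries from the first half to the second are $+1$. Let $A_1,A_2$ be the two diagonal blocks, and let $G_i$ be the boundary block of $(y+A_i)^{-1}$. Then
$$\det(y+A_u)=\det(y+A_1)\det(y+A_2)\det(1+G_1G_2).$$
Cauchy–Binet and Cauchy–Schwarz give
$$\det(1+G_1G_2)^2\le\det(1+G_1G_1^T)\det(1+G_2^TG_2).$$
Hence $2F_y(u)\le F_y(u')+F_y(u'')$, where $u'$ and $u''$ have blocks $(A_1,-A_1)$ and $(-A_2,A_2)$. These configurations have mirrored vortices and none on the cuts.

Take a maximizer of $F_y$ with the largest number of vortex-free rows. If some row had a vortex, cutting there would produce a maximizer with more such rows. So $F_y$ is maximized by a flat configuration.

*Large $y$.* Expand $F_y$ in closed walks. At most $Ck^23^kv(u)$ walks of length $k$ distinguish $u$ from $u_0$, since they must enclose a vortex or wind around the torus. None has length below six. The hexagons contribute $4v(u)y^{-6}$ to $F_y(u_0)-F_y(u)$. This difference is therefore at least $2v(u)y^{-6}$ for $y\ge y_0$.

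*Comparison of flat sectors.* For flat $u$, $F_y(u)$ is a Riemann sum. For $y\ge L^{-1/2}$, analyticity shows that the four sums differ by a quantity whose integral tends to zero. For smaller $y$, the summand has second derivatives $O(\operatorname{dist}(p,\pm p_*)^{-2})$. The midpoint rule then bounds the differences by $C(\log L+|\log y|)$, and this integral also tends to zero. Now (2) gives $E_u-E_{u_0}\ge cv(u)$.

*Nearby parameters.* Let $d$ be the distance from a site $j$ to the nearest vortex, capped at $L/10$. Put $\lambda=d^{-5/6}$ and split $|s|=|s|(1-\chi(s/\lambda))+|s|\chi(s/\lambda)$, with $\chi\ge0$ a smooth cutoff. By polynomial approximation, the first function and $\chi(s/\lambda)$ have the same $jj$ entries at $D_u$ and $D_{u_0}$, up to $O(d^{-\infty})$. The second function lies between $0$ and $C\lambda\chi(s/\lambda)$, whose flat diagonal entry is $O(\lambda^3)$. Thus
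$$\big||D_u|_{jj}-|D_{u_0}|_{jj}\big|\le Cd^{-5/2}$$
uniformly in the parameters. Changing the parameters by $\delta$ changes $|D_u|$ by $O(\delta^{1/2})$ in norm. It therefore changes $E_u-E_{u_0}$ by at most $Cv(u)(R^2\delta^{1/2}+R^{-1/2})$ for any fixed $R$. Choose $R$ large and then $\delta$ small. ∎

## 3. Conventions

In §§3–7, $H_0$ is $H_{J,\kappa}$ shifted to have ground energy zero, with $J=(1,1,1)+O(h^2)$ and $\kappa$ a nonzero multiple of $h^3$. So $m\asymp h^3$, and the flat vacuum energies agree up to $\epsilon_L$.

Let $P$ project on the three physical vacua, and let $P_E=1(H_0\le E)$. Fix a ground state $\omega$ of $H_0$, and call its sector the *reference sector*.

Let $O^d$ be the average of an operator $O$ over conjugation by products of the $w_p$, and let $O^o=O-O^d$. We call $O$ *neutral* if $O=O^d$ and *flux-changing* if $O=O^o$. Suppose $O$ is supported in a ball. In every sector without vortices near that ball we can take $u=1$ there. Then $O^d$ becomes a fixed even polynomial $O^\flat$ in the nearby $c_j$.

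**Families.** A family $O=(O_x)$ is indexed by unit cells. In Hamiltonians and exponents, $O$ means $\sum_xO_x$. Let $O_{x,r}$ be the normalized partial trace of $O_x$ onto the ball $B(x,r)$, and put
$$\|O\|=\sup_x\|O_x\|,\qquad \|O\|_k=\|O\|+\sup_{x,r}r^k\|O_x-O_{x,r}\|.$$
All our families are quasi-local: at fixed $h$, every $\|O\|_k$ is bounded uniformly in $L$.

Each inequality in the following definitions is required for small enough $h$ and $L\ge L_0(h)$.

- $a\prec b$ means $a\le h^{-\eta}b+h^k$ for all $\eta,k>0$.
- $O$ is *tame* if for each $k$ there is $p$ with $\|O\|_k\le h^{-p}$.
- $O$ is *negligible* if $\|O\|_k\le h^k$ for all $k$.
- $O$ is *$\ell$-local* if it is tame and $\|O_x-O_{x,r}\|\le h^kr^{-k}$ for $r\ge h^{-\eta}\ell$, for all $\eta,k>0$.

A *tame unitary* is the time-one evolution of a time-dependent, uniformly tame family. A number that tends to zero as $L\to\infty$ is negligible after enlarging $L_0$.

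The definitions involve countably many conditions, so diagonal arguments apply. For example, an $\ell$-local family is supported in balls of some radius $r\prec\ell$, up to a negligible family. We may take this $r$ so large that errors $h^{-C}C_k(r/\ell)^{-k}$, available for every $k$, are negligible.

**Locality.** We use two consequences of Lieb–Robinson bounds.

**(L1)** For each $k$ there is $p$ such that evolution by $H$ satisfies
$$\|\tau_t(O)\|_k\le C_k\big((1+|t|)(1+\|H\|_p)\big)^p\|O\|_p .$$
To bound the tail at distance $r$, truncate $H$ at range $r^{1/5}$, apply the finite-range bound, and restore the rest by Duhamel's formula, as in [14]. So tame unitaries preserve tame families and negligible families.

**(L2)** If $S$ and $O$ are $\ell$-local, then $[S,O]_x=[\sum_yS_y,O_x]$ is $\ell$-local and has norm $\prec\ell^2\|S\|\|O\|$. Conjugation by a unitary $e^S$ preserves $\ell$-locality if $\ell^2\|S\|\le1$. So does evolution by $H_0+V$ for times $|t|\prec\ell$, if $V$ is $\ell$-local and $\ell^3\|V\|\le1$. For this last statement, apply the bound first to $H_0$ and then to $V$ in the interaction picture.

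**Filters** [15]. An operator has frequency $s$ if $[H,O]=sO$. Fix a smooth even cutoff $\chi$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. The filters at scale $\lambda$ are
$$\overline O=\chi(\operatorname{ad}_H/\lambda)O,\qquad I(O)=\frac{1-\chi(\operatorname{ad}_H/\lambda)}{\operatorname{ad}_H}\,O .$$
They are integrals of $\tau_t(O)$ against kernels that decay rapidly on the time scale $1/\lambda$, and
$$[H,I(O)]=O-\overline O,\qquad\|\overline O\|\le C\|O\|,\qquad\|I(O)\|\le C\|O\|/\lambda .$$
If $O$ is Hermitian, then $I(O)$ is anti-Hermitian.

## 4. Local operators at low energy

Let $0\le\theta\le1$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. In every sector define the annihilators at scale $\lambda$ by
$$a_y=2^{-1/2}c\big(\theta(-D_u/\lambda)\delta_y\big).$$
By (P), $a_y^*a_y$ is a neutral $\lambda^{-1}$-local spin operator. Proposition 2 gives
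$$H_0\ge\Delta N_v+\lambda\sum_ya_y^*a_y-\epsilon_L. \tag{3}$$
In the reference Fock space, let $\Gamma$ project on the states whose particles all have energy at most $2\lambda$.

**Lemma 3.** Let $0\le O\le1$ be supported in $B=B(x,r)$, with $r\le L/50$.

(a) If a unit vector $\psi$ has no vortex in $B(x,4r)$, then
$$\langle\psi,O\psi\rangle\le\|\Gamma O^\flat\Gamma\|+C\sum_{y\in B(x,3r)}\|a_y\psi\|+C_kr^2(\lambda r)^{-k}.$$

(b) If $\lambda=h^p$ with $0<p\ne3$, and $\lambda r\prec1$, then $\|\Gamma O^\flat\Gamma\|\le\|P_EOP_E\|+\text{negligible}$ for some $E\prec\lambda$.

*Proof.* (a) We may assume that $\psi$ lies in one sector, with $u=1$ on $B(x,4r)$. Regard $\psi$ as a Fock vector. By (P), we may use the $a_y$ of the reference sector.

Add auxiliary fermions $d_y$ in their vacuum. Let $G=\sum_yG_y$, where $G_y=\frac\pi2(d_y^*a_y-a_y^*d_y)$. The unitary $e^G$ moves every particle of energy at least $2\lambda$ into the auxiliary system. So with $O(s)=e^{-sG}O^\flat e^{sG}$, the expectation of $O(1)$ is at most $\|\Gamma O^\flat\Gamma\|$.

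Now $O'(s)=\sum_y[O(s),G_y]$. The term with index $y$ has expectation at most $C\|a_y\psi\|$ in absolute value. For $y\notin B(x,3r)$, note instead that $e^{sG}G_ye^{-sG}$ is bilinear in fields localized at $y$ in the sense of (P). Its commutator with $O^\flat$ is $O((\lambda|y-x|)^{-k})$. Integrate over $s$.

(b) If $p>3$, then $\Gamma$ projects on the vacuum and there is nothing to prove.

If $p<3$, modes of energy at most $2\lambda$ have momenta within $C\lambda$ of $\pm p_*$. On $B$, Taylor-expand their plane waves about $\pm p_*$ to a degree $M\approx C\lambda r+\log^2h$. This produces a subspace $\mathcal S$ of these modes, of dimension $O(M^2)\prec1$, whose orthogonal complement among them has negligible restriction to $B$, even in trace norm.

Average $\Gamma O^\flat\Gamma$ successively over conjugation by the Majorana operators of that complement. With negligible error it becomes an even operator on the Fock space of $\mathcal S$. Its norm is attained on a state of definite parity and energy $\prec\lambda$. If the parity is unphysical, add one plane wave with energy in $(2\lambda,3\lambda)$. This changes the expectation by $O(r/L)$. ∎

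Apply (a) to $O$ and $1-O$, with $\lambda=m/3$ and $r=L/50$. For every quasi-local family we obtain
$$PO_xP=\omega(O_x)P+\epsilon_L. \tag{4}$$

Let $\partial_f$ be the graded derivation with $\partial_fc_j=f_j$. Its norm is at most $C\|f\|$. Let $\phi_e,\phi_o$ be the plane waves of momentum $p_*$ on the even and odd sublattices. Define
$$s_V(E)=\sup_x\|P_E(V_x-\omega(V_x))P_E\|.$$
For translation-covariant $V$, define the $2\times2$ *mass matrix*
$$\mathfrak m(V)_{ab}=\omega\big(\partial_{\bar\phi_a}\partial_{\phi_b}V_x^\flat\big).$$

**Lemma 4.** Let $h^4\le E\le\Delta/2$.

(a) If $V$ is $\ell$-local, then $s_V(E)\prec(E\ell)^2\|V\|$.

(b) If $V$ is $1$-local and translation covariant, its terms can be regrouped, without changing their sum, so that $s_V(E)\prec E^2|\mathfrak m(V)|+E^3\|V\|$.

*Proof.* Truncate $V_x$ to a ball $B$ of radius $r\prec\ell$. We may assume $Er\le1$ and work in one flat sector. Let $\chi_E$ project on momenta within $CE$ of $\pm p_*$. Taylor expansion of the plane waves gives the trace-norm bounds
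$$\|\chi_E1_B\|_1\le CEr,\qquad\Big\|\chi_E1_B-\sum_\phi|g_\phi\rangle\langle1_B\phi|\Big\|_1\le C(Er)^2 .$$
Here $\phi$ runs over $\phi_e,\phi_o,\bar\phi_e,\bar\phi_o$, and $\|g_\phi\|\le CE$.

Expand $V_x^\flat$ in Wick monomials of the $c(f_i)$, where $(f_i)$ is a real singular basis for $\chi_E1_B$. The coefficients are vacuum expectations of $\partial_{f_{i_1}}\cdots\partial_{f_{i_q}}V_x^\flat$. Between two projections $P_E$, each $f_i$ may be replaced by $\chi_Ef_i$. So the part of degree $q$ is bounded by $(CEr)^q\|V\|/q!$. Only even degrees occur, which proves (a).

Up to $C(Er)^3\|V\|$, the quadratic part is bounded by $CE^2\max|\omega(\partial_\phi\partial_{\phi'}V_x^\flat)|$. Take a primitive lattice vector $e$ and put $\vartheta=2p_*\cdot e$, so that $\cos\vartheta\approx-\frac12$. Replace $V_x$ by
$$\frac{V_{x-e}-2\cos\vartheta\,V_x+V_{x+e}}{2-2\cos\vartheta}.$$
This cancels the entries of total momentum $\pm2p_*$ and leaves $\mathfrak m(V)$. ∎

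## 5. Negligible perturbations

Call a tame Hamiltonian $H$ *good* if it satisfies (1), in place of $H(h)$, for some tame unitary $U$ and some number $E$. Call it *neutrally good* if $U$ can be chosen neutral. This section adapts the strategy of [8,9].

**Lemma 5.** There is $p$ such that every Hermitian family with $\|W_xP\|=\epsilon_L$ satisfies
$$\pm W\le h^{-p}\|W\|_pH_0+\epsilon_L .$$

*Proof.* We first record an identity. Write $a(f)=2^{-1/2}c(f)$ for $f$ in the negative spectral subspace of $D_u$. If $Q=\sum_ia(g_i)^*a(g_i)$ and $X=\sum_i|g_i\rangle\langle g_i|$, then $a(f)e^{-sQ}=e^{-sQ}a(e^{-sX}f)$. Hence
$$\|a(f)e^{-sQ}\|\le e^{-s}\|f\|+s\|Xf-f\|. \tag{5}$$

Take $\lambda=m/3$ and fix $x$. Let $Q_r$ be the sum of all $a_y^*a_y$ and $v_p$ in $B(x,r)$, and let $F_r=e^{-rQ_r}$. In this proof, "small" means at most $h^{-p_k}C_kr^{-k}$ for every $k$.

In sectors with a vortex in the ball, $\|F_r\|\le e^{-r}$. In the other sectors we use (5) and (P), together with the fact that $\theta(-D_u/\lambda)$ is a projection when $u$ is flat. In both cases $\|a_yF_r\|$ is small for $y\in B(x,r/2)$.

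Since $(1-F_{r'})^2\le r'Q_{r'}$, the operator $(1-F_{r'})F_r$ is small for $r'\le r/2$. So $M_i=F_1F_2F_4\cdots F_{2^i}$ equals $F_{2^i}$ up to a small error. Apply Lemma 3(a) to the square of $W_{x,2^i/6}$. This gives
$$\|W_xM_i\|\le\eta_i:=h^{-p}\|W\|_p2^{-10i}+\epsilon_L .$$
At a final index $i_*$ with $2^{i_*}\asymp L$, it gives $\|W_xM_{i_*}\|=\epsilon_L$.

Insert $1=M_{i_*}+\sum_{i\le i_*}M_{i-1}(1-F_{2^i})$, with $M_{-1}=1$, on both sides of $W_x$. For a unit vector $\psi$,
$$|\langle\psi,W_x\psi\rangle|\le\sum_{i,j}\eta_{\max(i,j)-1}\|(1-F_{2^i})\psi\|\,\|(1-F_{2^j})\psi\|+\epsilon_L .$$
This is at most $Ch^{-p}\|W\|_p\sum_i2^{-8i}\langle\psi,Q_{2^i}\psi\rangle+\epsilon_L$. Sum over $x$ and use (3). ∎

**Proposition 6.** If $H$ is good and $R$ is Hermitian and negligible, then $H+R$ is good. If $H$ and $R$ are neutral, the same holds for "neutrally good".

*Proof.* After conjugating we may assume $U=1$. By the min–max principle, $H$ has three low eigenvalues and then a gap $(1+o(1))m$. Its low spectral projection $P'$ satisfies $\|P'-P\|=\epsilon_L$.

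Put $H_s=H+sR$, and filter with $H_s$ at scale $m/4$. Solve $\dot U_s=U_sI_s(R)$ with $U_0=1$. Then
$$U_sH_sU_s^*=H+W(s),\qquad W_x(s)=\int_0^sU_t\,\overline{R_x}(t)\,U_t^*\,dt .$$
By (L1), $W(s)$ is negligible.

As long as $E_4-E_3>m/2$ for $H_t$, each $\overline{R_x}(t)$ commutes with the low spectral projection of $H_t$. The low spectral projection of $U_tH_tU_t^*$ is then constant and equal to $P'$. So each $W_x(s)$ commutes with $P'$. By (4), $(W_x-\omega(W_x))P=\epsilon_L$.

Lemma 5 now shows that $H_s$ is good, uniformly in $s$. Its gap is therefore still $(1+o(1))m$. By continuity the argument reaches $s=1$. All operations preserve neutrality. ∎

## 6. Detectors

We need bounded operators that detect excitations above a scale $\lambda$. They must be controlled by an interacting Hamiltonian whose gap is not yet known.

**Lemma 7.** Let $\lambda=1/\ell=h^p$ with $0<p<4$ and $p\ne3$, and let $r\prec\ell$. If $p<3$, let $V$ be neutral, Hermitian and $\ell$-local, with $\ell^3\|V\|\le1$. If $p>3$, let $V=0$. Put $H'=H_0+V$ and $E'=\min\operatorname{spec}H'$.

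There are neutral Hermitian $\ell$-local families $q[V]$ with these properties.

(a) $\|q[V]\|\prec1$, and $\|q[V]-q[\tilde V]\|\prec\ell^3\|V-\tilde V\|$.

(b) $\sum_xq_x[V]^2\le h^{-o(1)}\ell^3(H'-E'+N_v)+\epsilon_L$.

(c) For some $E\prec\lambda$, every $O$ supported in $B(x,r)$ with $\|O\|\le1$ satisfies $\|O(1-q_x[0])\|\le\|OP_E\|+\text{negligible}$.

(d) $\|q_x[0]P_{\lambda/4}\|$ is negligible.

*Proof.* Enlarge $r$ as in §3. Put
$$s=\log^2h,\qquad t_0=s\ell,\qquad w(t)=\frac1{\pi t_0\cosh(t/t_0)} .$$
Let $a'_y(t)$ be the annihilators at scale $\lambda/2$, evolved by $H_0$. For a radius $R\prec\ell$ sufficiently larger than $r$ and $t_0$, define
$$Q=\sum_{y\in B(x,R)}\int w(t)\,a_y'(t)^*a'_y(t)\,dt,\qquad q^0_x=1-\Pi e^{-2sQ}.$$
Here $\Pi$ projects on the absence of vortices in $B(x,4r)$.

*The free detector.* The cutoff defining $a'$ equals one on the support of the cutoff defining $a$. So for $y\in B(x,3r)$, the error $Xf-f$ in (5) is negligible, and hence so is $a_ye^{-2sQ}$. Lemma 3 gives (c) for $q^0$. Property (d) holds because $QP_{\lambda/4}=0$.

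Since $(q^0)^2\le1-\Pi+2sQ$, inequality (3) gives (b) for $V=0$. This settles the case $p>3$. From now on let $p<3$.

*A square root with negative frequency.* Let $g$ be $\chi(8D_u/\lambda)\delta_x$, divided by its norm in the reference sector. That norm is at least $c\lambda$, because $\lambda\gg m$. The vector $g$ is real, so $c(g)^2=\|g\|^2$. This equals $1$ on the range of $\Pi$, up to a negligible error.

Let $u_{xy}$ be the product of $u$ along a shortest path from $x$ to $y$. Define the column of gauge-invariant operators
$$\beta_x=\Big(\sqrt{2w(t)}\;\Pi\,u_{xy}\,c(g)\,a_y'(t)\,e^{-vQ}\Big)_{y\in B(x,R),\ t\in\mathbb R,\ 0\le v\le s}.$$
It maps the Hilbert space into its tensor product with an auxiliary $L^2$ space, which we place at $x$. It is neutral and $\ell$-local. Integrating over $v$ gives $\beta_x^*\beta_x=\Pi(1-e^{-2sQ})$, up to a negligible error.

For $|\sigma|\le t_0$, a contour shift shows that $e^{\sigma H_0}Qe^{-\sigma H_0}$ is $Q$ with $w(t)$ replaced by $w(t+i\sigma)$. That weight has positive real part. Hence $\|e^{\sigma H_0}e^{-vQ}e^{-\sigma H_0}\|\le1$.

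The frequencies of $c(g)a'_y$ lie in $[-C,-3\lambda/8]$. Therefore
$$\|e^{t_0H_0}\beta_xe^{-t_0H_0}\|\le h^{-C}e^{-3s/8},\qquad\|e^{-H_0}\beta_xe^{H_0}\|\le h^{-C}.$$
Let $f$ be a smooth cutoff, equal to $1$ on $[-1/h,-\lambda/4]$ and supported in $[-2/h,-\lambda/8]$. Its time kernel has $L^1$ norm $\prec1$. By the displayed estimates, the two tails of $1-f$ contribute at most $h^{-C}e^{-s/8}$ and $h^{-C}e^{-1/h}$. So $f(\operatorname{ad}_{H_0})\beta_x-\beta_x$ is negligible.

*Dressing.* Define
$$\tilde\beta_x=f(\operatorname{ad}_{H'})\beta_x,\qquad q_x[V]=1-\Pi+\tilde\beta_x^*\tilde\beta_x .$$
Then $q[0]-q^0$ is negligible, so (c) and (d) hold. Locality and (a) follow from (L2) and Duhamel's formula.

For (b) we use an argument of Buchholz [16]. Let $\mathcal Q=\sum_x\tilde\beta_x^*\tilde\beta_x$. In $\mathcal Q^2$, commute $\tilde\beta_x$ past $\tilde\beta_y^*$ and apply Cauchy–Schwarz. Locality gives
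$$\|\mathcal Q\psi\|^2\le\sum_x\langle\tilde\beta_x\psi,\mathcal Q\tilde\beta_x\psi\rangle+c_*\langle\psi,\mathcal Q\psi\rangle,\qquad c_*\prec\ell^2 .$$
Each $\tilde\beta_x$ lowers $H'$ by at least $\lambda/8$. Let $b_k$ be the norm of $\mathcal Q$ compressed to $\{H'-E'<k\lambda/8\}$. Then $b_1=0$, and a top eigenvector gives $b_k^2\le(b_{k-1}+c_*)b_k$. Thus $b_k\le kc_*$.

Finally, decompose the spectrum of $H'-E'$ dyadically, starting at $\lambda/8$. Since $\mathcal Q$ changes the energy by at most $2/h$, it couples each block to $O(|\log h|)$ others. Hence
$$\mathcal Q\le C|\log h|\,c_*\,\ell\,(H'-E').$$
Together with $\sum_x(1-\Pi)\le Cr^2N_v$, this proves (b). ∎

## 7. The renormalization step

**Proposition 8.** Let $\lambda=1/\ell=h^p$ with $0<p<4$ and $p\ne3$. Let $V$ and $T$ be Hermitian and $\ell$-local, with $T$ flux-changing and $T_xP_{\Delta/2}=0$. Assume
$$\delta:=\ell^3(\|V\|+\|T\|)\le h^{1/6},$$
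and put $\gamma=\ell^3\|V\|^2+\delta\|V^o\|+\delta^2\|V\|$.

(a) If $p>3$, then $H_0+T+V$ is good.

(b) If $p<3$, there is a neutral Hermitian $\ell$-local $V'$ with
$$\|V'\|\prec s_V(E_*)+\gamma\quad\text{for some }\lambda\le E_*\prec\lambda, \tag{6}$$
$$s_{V'}(E)\prec s_V(E)+(E\ell)^2\gamma\quad\text{for }h^4\le E\le\lambda/4, \tag{7}$$
such that $H_0+T+V$ is good whenever $H_0+V'$ is neutrally good.

If $T=0$ and $V$ is neutral, both conclusions hold with "neutrally good".

*Proof.* We perform successive filtered Schrieffer–Wolff rotations (compare [17]). Modulo constants and negligible families, the Hamiltonian at stage $k$ is
$$H_0+V_k+W_k+X_k,\qquad W_k=\sum_{i=-1}^{k-1}q_i[V_k]\,Y_i\,q_i[V_k].$$
Products of families are taken termwise. Here $q_i$ is the detector of Lemma 7 for a support radius of $Y_i$.

Start with $V_0=0$, $X_0=V$ and $Y_{-1}=T$. This is legitimate because $T-q_{-1}[0]Tq_{-1}[0]$ is negligible, by Lemma 7(c).

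*One rotation.* Subtract constants so that $\omega(X_{k,x})=0$. Filter with $H_0$ at scale $\lambda$, and set
$$Y_k=\overline{X_k},\qquad S_k=I(X_k),\qquad B_k=Y_k-q_k[0]Y_kq_k[0].$$
For $E\prec\lambda$ we have $Y_{k,x}^oP_E=0$, because creating a vortex costs at least $\Delta$. Lemma 7(c) therefore shows that $B_k^o$ is negligible, and that
$$\|B_k^d\|\prec\sup_x\|P_{E+\lambda}X_{k,x}P_{E+\lambda}\|. \tag{8}$$
If $p>3$, the right side is negligible by (4), and we keep $V_{k+1}=0$. If $p<3$, put $V_{k+1}=V_k+B_k^d$.

Conjugate by $e^{S_k}$ and use $[S_k,H_0]=Y_k-X_k$. The new remainder $X_{k+1}$ consists of:

- iterated commutators of $S_k$ with $V_k$, $W_k$, $X_k$ and $Y_k$;
- the change in $W_k$ when $V_k$ is replaced by $V_{k+1}$;
- the difference $q_k[0]Y_kq_k[0]-q_k[V_{k+1}]Y_kq_k[V_{k+1}]$.

By (L2) and Lemma 7(a), these terms are $\ell$-local and have norm $\prec\delta\|X_k\|$. So $\|X_k\|\prec\delta^k\|V\|$ for each fixed $k$.

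Moreover $\|X_1^d\|\prec\gamma$. Indeed, $qTq$ is flux-changing, so it contributes to $X_1^d$ only through $S_0^o$ or through at least two commutators. All terms without $T$ are $\prec\ell^3\|V\|^2$.

*Conclusion.* Let the number of rotations tend to infinity slowly enough as $h\to0$. By the diagonal argument all these estimates persist, and the remainder becomes negligible. We obtain a tame unitary $U$ with
$$U(H_0+T+V)U^*=H'+W+R+\text{const},\qquad H'=H_0+V',$$
where $R$ is negligible. Since $\pm qYq\le\|Y\|q^2$, Lemma 7(b) gives
$$\pm W\le h^{1/7}(H'-E'+N_v)+\epsilon_L. \tag{9}$$
Suppose $H'$ is neutrally good, which is trivially true if $p>3$. Its unitary commutes with $N_v$. So (9) and (3) show that $H'+W$ is good with the same unitary. Proposition 6 then adds $R$. All steps are neutral if the input is.

Finally, $\|V'-B_0^d\|\prec\gamma$, so (8) gives (6). For $E\le\lambda/4$, Lemma 7(d) shows that $P_EB^d_{0,x}P_E=P_EY_{0,x}P_E$ up to a negligible error. This has norm at most $Cs_V(E)$. Lemma 4(a), applied to $V'-B_0^d$, gives (7). ∎

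## 8. The first three orders

**Proposition 9.** Let $\kappa=16\mu n_1n_2n_3h^3$, with $\mu$ as in (14). For some $J=(1,1,1)+O(h^2)$, a tame unitary transforms $H(h)$ into $H_0+T+V+\text{const}$. Here $T$ and $V$ are Hermitian and $1$-local, $T$ is flux-changing, $T_xP_{\Delta/2}=0$, and
$$\|T\|\prec h,\qquad\|V\|\prec h^2,\qquad\|V^o\|\prec h^3,\qquad s_V(E)\prec h^2E^3+h^4E^2 .$$

We use that $\mu\ne0$, which is proved independently in §9.

*Proof.* **Normal form.** Filter with $H_K$ at scale $\Delta/8$. Choose $S=hS_1+h^2S_2+h^3S_3$ recursively by $S_k=I(B_k^o)$, where $B_k$ is the coefficient of $h^k$ before $S_k$ is included. Then
$$e^SH(h)e^{-S}=H_K+hZ_1+h^2Z_2+h^3Z_3+O(h^4)$$
in every seminorm. The $Z_k$ are translation covariant and independent of $h$. Each $Z_k^o$ has frequencies of modulus at most $\Delta/8$, and $Z_1=Z_1^o$.

Let $\mathfrak m_K$ be the mass matrix computed with the vacuum $\omega_K$ and the Dirac points of $H_K$, in infinite volume. Time reversal multiplies $Z_k$ by $(-1)^k$. On the Majorana operators it is antilinear, with opposite signs on the two sublattices. Hence $\mathfrak m_K(Z_2)$ is off-diagonal and $\mathfrak m_K(Z_3)$ is diagonal.

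The off-diagonal entries of the three bond terms are proportional to the cube roots of unity, so they span $\mathbb C$ over $\mathbb R$. We can therefore choose $J=(1,1,1)+O(h^2)$ so that the change of bond terms has mass matrix $h^2\mathfrak m_K(Z_2)$. We claim that
$$\mathfrak m_K(Z_3)=16\mu\,n_1n_2n_3\,\mathfrak m_K(\Xi). \tag{10}$$

Assume (10) for now. Let $T$ be $\sum_kh^kZ_k^o$, filtered with $H_0$ at scale $\Delta/4$. Then $T_xP_{\Delta/2}=0$. Filtering with $H_K$ at this scale would change nothing, so by Duhamel's formula the filter changes the family by $O(h^3)$.

Let $V$ be what remains after subtracting $H_0+T$. The three norm bounds hold, and $\mathfrak m_K(V)=O(h^4)$. The Dirac points of $H_0$ and $H_K$ differ by $O(h^2)$. Their vacuum covariances differ entrywise by at most $C\int\min(1,h^2/|p|)\,d^2p=O(h^2)$. Interpolating linearly between the covariances gives $|\mathfrak m(V)-\mathfrak m_K(V)|\prec h^2\|V\|$. Lemma 4(b) now gives the bound on $s_V$.

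**Reduction of (10) to resolvents.** Let $\mathsf P$ be an eigenprojection of $H_K$ whose eigenvalue $E$ is within $\Delta/2$ of the bottom. Let $G=(H_K-E)^{-1}$ on sectors with vortices, and $G=0$ on flat sectors.

Write $e^{-S}=1+hU_1+h^2U_2+\cdots$, and compare powers of $h$ in $H(h)e^{-S}=e^{-S}(H_K+hZ_1+\cdots)$. Use $Z_k^o\mathsf P=0$. The first order gives $U_1\mathsf P=-GZ\mathsf P$. The second shows that the part of $U_2\mathsf P$ with vortices is $GZGZ\mathsf P$. The third gives
$$\mathsf PZ_3\mathsf P=\mathsf PZGZGZ\mathsf P .$$
The operator $\sigma_j^\alpha$ flips the two plaquettes adjacent to the $\alpha$-bond at $j$. Three flips cancel only if the three bonds meet at a site. Hence $\mathsf PZ_3\mathsf P=\mathsf P\sum_j\Theta_j\mathsf P$, where
$$\Theta_j=-n_1n_2n_3\sum_{(\alpha,\beta,\gamma)}\Sigma_\alpha I\big(\Sigma_\beta I(\Sigma_\gamma)\big),\qquad\Sigma_\alpha=\sigma_j^\alpha(1+K_{j\alpha}).$$
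The sum runs over permutations of $(1,2,3)$.

These compressions determine $\mathfrak m_K$. To see this, take $L\in6\mathbb N$, so that the periodic flat sector has four Majorana zero modes. Either parity of these modes can be made physical by adding one low-energy plane wave. By Wick's theorem, the compression of a covariant sum to such states is a scalar plus the quadratic form with coefficients $\mathfrak m_K$, up to an error that vanishes as $L\to\infty$. Thus $\mathfrak m_K(Z_3)=\mathfrak m_K(\Theta)$.

**Computation.** By inversion symmetry it suffices to compare the diagonal entries for $\Theta_0$ and $\Xi_0$ at an even site $0$. Label its neighbours $1,2,3$. On the infinite-volume Fock space, let $\mathsf H\ge0$ be the free Hamiltonian and $\Omega$ its vacuum. Put
$$K_\alpha=ic_0c_\alpha,\quad Q_\alpha=\tfrac12(1+K_\alpha),\quad \mathsf H_\alpha=\mathsf H+2K_\alpha,\quad G_\alpha=\mathsf H_\alpha^{-1},\quad A_\alpha=G_\alpha c_0Q_\alpha .$$
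Lemma 10 below gives $\mathsf H_\alpha\ge0.16$.

Conjugation by $\sigma_0^\alpha$ reverses the other two bonds at $0$, so it turns $\mathsf H$ into $c_0\mathsf H_\alpha c_0$. Also $\sigma_0^\alpha\sigma_0^\beta\sigma_0^\gamma=i\epsilon_{\alpha\beta\gamma}$. Thus $\big(\Sigma_\alpha I(\Sigma_\beta I(\Sigma_\gamma))\big)^\flat$ is the integral of
$$8i\epsilon_{\alpha\beta\gamma}\,Q_\alpha c_0e^{it\mathsf H_\alpha}Q_\beta e^{is\mathsf H_\gamma}c_0Q_\gamma e^{-i(t+s)\mathsf H}$$
against the two filter kernels.

For a zero mode $\phi$, the derivation $\partial_\phi$ kills $\mathsf H$ and acts on the other exponentials by Duhamel's formula. The filter function is $z\mapsto1/z$ on the spectrum of $\mathsf H_\alpha$. In vacuum expectations we may therefore differentiate
$$-8i\,n_1n_2n_3\sum\epsilon_{\alpha\beta\gamma}A_\alpha^*Q_\beta A_\gamma \tag{11}$$
by the Leibniz rule, with $\partial G_\alpha=-2G_\alpha(\partial K_\alpha)G_\alpha$.

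Zero modes on the even sublattice enter only through their value at $0$. Their second derivative vanishes by antisymmetry, as it does for $\Xi_0$.

Let $\phi,\phi'$ be zero modes on the odd sublattice, so that $\sum_\alpha\phi_\alpha=\sum_\alpha\phi'_\alpha=0$. Then $\phi_\alpha\phi'_\beta-\phi_\beta\phi'_\alpha=\epsilon_{\alpha\beta\gamma}\varpi$ for a single number $\varpi$. With $B_\alpha=G_\alpha(2c_0A_\alpha+\frac12)$ we have
$$\partial_\phi Q_\alpha=-\tfrac i2\phi_\alpha c_0,\qquad\partial_\phi A_\alpha=i\phi_\alpha B_\alpha,\qquad\partial_\phi A_\alpha^*=-i\phi_\alpha B^*_\alpha .$$
Two derivatives on the same factor give zero. Hence
$$\partial_\phi\partial_{\phi'}(A_\alpha^*Q_\beta A_\gamma)=\epsilon_{\alpha\beta\gamma}\varpi\big(B_\alpha^*Q_\beta B_\gamma+\tfrac12B_\alpha^*c_0A_\gamma+\tfrac12A^*_\alpha c_0B_\gamma\big). \tag{12}$$
Define
$$\zeta_\alpha=c_0G_\alpha c_0Q_\alpha\Omega,\qquad\xi_\alpha=G_\alpha\big(2\zeta_\alpha+\tfrac12\Omega\big), \tag{13}$$
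$$\mu=\operatorname{Re}\big[\langle\xi_1,Q_2\xi_3\rangle+\tfrac12\langle\xi_1,\zeta_3\rangle+\tfrac12\langle\zeta_1,\xi_3\rangle\big]. \tag{14}$$
By (11), (12) and rotation symmetry,
$$\omega_K(\partial_\phi\partial_{\phi'}\Theta_0^\flat)=-48i\,n_1n_2n_3\,\mu\,\varpi .$$
For $\Xi_0^\flat=i(c_1c_2+c_2c_3+c_3c_1)$ the same derivative is $-3i\varpi$. This proves (10). ∎

## 9. The mass coefficient is positive

Let $\rho=|1+e^{ip_1}+e^{ip_2}|$, and let $\langle\cdot\rangle$ denote the average over $p$. The one-particle energy of $\mathsf H$ is $2\rho$. The variable $\rho$ is the length of a three-step planar random walk. From [18,19] we use
$$\langle\rho^{-1}\rangle=\frac{3\cdot2^{1/3}}{16\pi^4}\Gamma(\tfrac13)^6=0.8964\ldots,\qquad\langle\rho\rangle=\langle\rho^{-1}\rangle+\frac{27\cdot2^{2/3}}{4\pi^4}\Gamma(\tfrac23)^6=1.5745\ldots$$
We also use its density for $r<1$, which is
$$\frac{2r}{\pi\sqrt3}\sum_{k\ge0}\langle\rho^{2k}\rangle\Big(\frac r3\Big)^{2k}\le\frac{2r}{\pi\sqrt3}\Big(1+\frac{r^2}{3(1-r^2)}\Big). \tag{15}$$
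The inequality follows from $\langle\rho^2\rangle=3$ and $\rho\le3$.

Let $\mathsf H_v=\mathsf H+K_1+K_2+K_3$, the Hamiltonian with site $0$ disconnected.

**Lemma 10.** $\mathsf H_v\ge5/4$ and $\mathsf H_\alpha\ge0.16$.

*Proof.* Put $t=y^2$ and $S=\langle(t+\rho^2)^{-1}\rangle$. Both perturbations have rank two. By the infinite-volume limit of (2), each spectrum is bounded below by $-\pi^{-1}\int_0^\infty\log\mathcal D\,dy$, where the determinant ratios are
$$\mathcal D_v=tS,\qquad \mathcal D_\alpha=\tfrac19(1+2tS)^2+4tS^2 .$$

Integrating one angle shows that $S$ is the average over $\vartheta$ of $|1+t+2iy+2\cos\vartheta|^{-1}$. Gauss's formula for this elliptic integral gives
$$S^{-1}=\operatorname{AGM}\Big(\sqrt R,\sqrt{(R+t^2+6t-3)/2}\Big),\qquad R^2=(1+t)^3(9+t).$$
We have $R\ge t^2+\frac{14}3t+3$, and the AGM is at least the geometric mean. Therefore
$$S^{-4}\ge\big(t^2+\tfrac{14}3t+3\big)\big(t^2+\tfrac{16}3t\big)\ge t(t+1)(t+4)^2 .$$
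Since $\int_0^\infty\log(1+a^2/y^2)\,dy=\pi a$, we get $\mathsf H_v\ge(1+2+2)/4$.

Also $S\le1/(2\sqrt y)$. For $y\le32/45$ this gives
$$\mathcal D_\alpha\le\tfrac19(1+y^{3/2})^2+y\le\tfrac19+\tfrac54y .$$
For all $y$, the reflection positivity step of Proposition 2 gives $\mathcal D_\alpha\le1$. Hence $\mathsf H_\alpha\ge\frac4{45\pi}(8-\log9)>0.16$. ∎

**Proposition 11.** $\mu>0$.

*Proof.* We drop the index $3$ from $\xi_3,\zeta_3,K_3,Q_3$.

**Step 1: a formula for $\mu$.** By (13), $2K_\alpha\xi_\alpha=2\zeta_\alpha+\frac12\Omega-\mathsf H\xi_\alpha$. Substitute $K_2=\mathsf H_v-\mathsf H-K_1-K_3$ in (14). The $\zeta$ terms cancel, and
$$2\mu=\operatorname{Re}\langle\xi_1,(1+\mathsf H_v)\xi\rangle-\tfrac12\operatorname{Re}\langle\Omega,\xi\rangle. \tag{16}$$
Here $\xi_1=\mathcal R\xi$, where $\mathcal R$ is the rotation by $2\pi/3$ about site $0$.

Let $a_k$, with energies $\varepsilon_k$, be the annihilators for the orthogonal complement of the rotation-invariant one-particle states. Their number operator commutes with $\mathsf H_v$ and $\mathcal R$. The operator $\operatorname{Re}\mathcal R$ equals $1$ when that number is zero, and is always at least $-\frac12$. By Lemma 10,
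$$\operatorname{Re}\langle\xi_1,(1+\mathsf H_v)\xi\rangle\ge\tfrac94\|\xi\|^2-\int\Big\langle a_k\xi,\Big(\tfrac{11}4+\tfrac12(\mathsf H_v+\varepsilon_k)\Big)a_k\xi\Big\rangle dk. \tag{17}$$

**Step 2: pull-through.** We have $\{a_k,c_0\}=0$. Put $g_k=\{a_k,c_3\}$. The energy distribution $\nu$ of $|g_k|^2dk$ is
$$\int f\,d\nu=\big\langle(1-\rho^2/9)f(2\rho)\big\rangle ,$$
because the invariant part of $c_3\Omega$ is $\mathsf Hc_0\Omega/6$, up to a phase.

Write $\varepsilon=\varepsilon_k$ and $G(\varepsilon)=(\mathsf H_3+\varepsilon)^{-1}$. From $[a_k,K]=-ig_kc_0$ we get
$$a_kG(0)=G(\varepsilon)\big(a_k+2ig_kc_0G(0)\big).$$
Put $\psi=2\zeta+\frac12\Omega$. One application gives $a_k\zeta=-ig_kc_0G(\varepsilon)\psi$. A second gives
$$a_k\xi=2ig_kG(\varepsilon)c_0\big(G(0)-G(\varepsilon)\big)\psi=2ig_k\,\varepsilon\,c_0z,\qquad z=c_0G(\varepsilon)c_0G(\varepsilon)\xi .$$
Let $Y=\mathsf H_v+\varepsilon$, which commutes with $c_0$. The integrand in (17) is then $4|g_k|^2\varepsilon^2\langle z,(\frac{11}4+\frac12Y)z\rangle$. We bound it by $|g_k|^2\Phi(\varepsilon)\|\xi\|^2$ in two ways.

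Let $\mathsf K=K_1+K_2-K_3$. Then
$$\mathsf K^2=3,\qquad \mathsf H_3+\varepsilon=Y-\mathsf K,\qquad c_0(\mathsf H_3+\varepsilon)c_0=Y+\mathsf K ,$$
and $(Y-\mathsf K)(Y+\mathsf K)z=\xi$.

First, both factors are at least $0.16+\varepsilon$, and $Y\le Y+\mathsf K+\sqrt3$. So we may take
$$\Phi_1(\varepsilon)=\frac{\varepsilon^2(14.8+2\varepsilon)}{(0.16+\varepsilon)^4}.$$

Second, $\operatorname{Re}\langle z,\xi\rangle=\langle z,(Y^2-3)z\rangle$, and $Y\ge y_*:=\varepsilon+\frac54$. If $y_*^2>3$, this gives $\langle z,(Y^2-3)z\rangle\le\|\xi\|^2/(y_*^2-3)$. The function $(\frac{11}4+\frac y2)/(y^2-3)$ decreases for $y>\sqrt3$. So we may also take
$$\Phi_2(\varepsilon)=\frac{\varepsilon^2(13.5+2\varepsilon)}{\big((\varepsilon+\frac54)^2-3\big)^2}.$$

**Step 3: integration.** Use $\Phi_1$ for $\varepsilon\le\frac34$, together with $\varepsilon^3/(a+\varepsilon)^4\le27/(256a)$. Use $\Phi_2$ for larger $\varepsilon$. There $\varepsilon\Phi_2(\varepsilon)$ decreases, because its derivative in $u=1/\varepsilon$ has the sign of $112-712u+1863u^2>0$. Combining this with (15) gives the following upper bounds.

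| range of $\varepsilon$ | $\varepsilon\Phi(\varepsilon)$ | $d\nu/(\varepsilon\,d\varepsilon)$ |
|---|---|---|
| $[0,3/4]$ | $10.8$ | $0.097$ |
| $[3/4,1]$ | $6.4$ | $0.103$ |
| $[1,3/2]$ | $3.7$ | $0.132$ |
| $[3/2,6]$ | $2.7$ | not needed |

Also $\int d\nu/\varepsilon=\frac12\big(\langle\rho^{-1}\rangle-\langle\rho\rangle/9\big)<0.361$. Hence
$$\int\Phi\,d\nu\le2.7(0.361)+8.1(0.75)(0.097)+3.7(0.25)(0.103)+(0.5)(0.132)<1.73 .$$
By (16) and (17),
$$2\mu\ge0.52\|\xi\|^2-\tfrac12\operatorname{Re}\langle\Omega,\xi\rangle. \tag{18}$$

**Step 4: the linear term.** Let $k_0=\langle\Omega,K\Omega\rangle=\langle\rho\rangle/3$, so that $0<k_0<1/\sqrt3$.

Inversion about the midpoint of bond $3$ sends $c_0\mapsto c_3$ and $c_3\mapsto-c_0$, and it preserves $\mathsf H_3$. It multiplies $c_0Q\Omega$ by $-i$ and $c_0(1-Q)\Omega$ by $i$. Thus
$$\langle\Omega,\zeta\rangle=\langle Q\Omega,(c_0\mathsf H_3c_0)^{-1}Q\Omega\rangle .$$
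We have $\|Q\Omega\|^2=(1+k_0)/2$. Since $K$ anticommutes with exactly four bond operators,
$$\langle Q\Omega,c_0\mathsf H_3c_0Q\Omega\rangle=\tfrac14\langle K\Omega,\mathsf HK\Omega\rangle=2k_0 .$$
Jensen's inequality gives $\langle\Omega,\zeta\rangle\ge(1+k_0)^2/(8k_0)$. As $\mathsf H_3\Omega=2K\Omega$,
$$\langle K\Omega,\xi-\tfrac12\Omega\rangle=\tfrac14+\langle\Omega,\zeta\rangle-\tfrac{k_0}2\ge\tfrac12+\frac{1-3k_0^2}{8k_0}>\tfrac12 .$$
Hence $\|\xi-\frac12\Omega\|>\frac12$, which means $\|\xi\|^2>\operatorname{Re}\langle\Omega,\xi\rangle$. Now (18) gives $\mu>0$. ∎

## 10. Proof of Theorem 1

Put
$$\sigma(E)=h^2E^3+h^{7/2}E^2,\qquad\lambda_j=h^{(2j-1)/20}\quad(1\le j\le31).$$
Starting from Proposition 9, apply Proposition 8(b) at the scales $\lambda_1,\dots,\lambda_{30}$. We claim that the resulting neutral families $V^{(j)}$ satisfy
$$\|V^{(j)}\|\prec\sigma(\lambda_j),\qquad s_{V^{(j)}}(E)\prec\sigma(E)\quad(h^4\le E\le\lambda_j/4).$$
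By (6) and (7), it suffices to check at each step that $\delta\le h^{1/6}$ and $\ell^2\gamma\prec h^{7/2}$.

At the first step, $\delta\prec h^{17/20}$ and $\ell^2\gamma\prec\ell^8h^4=h^{18/5}$.

At later steps $T=0$ and $V^o=0$. The previous scale satisfies $\lambda_j\ge h^3$, and the new length is $\ell=h^{-1/10}/\lambda_j$. Therefore
$$\delta\prec h^{-3/10}\big(h^2+h^{7/2}/\lambda_j\big)\prec h^{1/5},$$
$$\ell^2\gamma\prec\ell^5\sigma(\lambda_j)^2\prec h^{-1/2}\big(h^4\lambda_j+h^7/\lambda_j\big)\prec h^{7/2}.$$
This proves the claim.

The same bound on $\delta$ holds at $\lambda_{31}=h^{61/20}$. So Proposition 8(a) shows that $H_0+V^{(30)}$ is neutrally good. Going back through the steps, every $H_0+V^{(j)}$ is neutrally good, and $H(h)$ is good. This is part 3.

The operator $H_0$ has three eigenvalues of size $\epsilon_L$. Its fourth eigenvalue tends to $m$ as $L\to\infty$, and is attained by one fermion in the fourth flat sector. Since $m=(6\sqrt3+o(1))|\kappa|$, the min–max principle gives part 1.

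By (1), the low spectral projection of $UH(h)U^*$ is $P+\epsilon_L$. Part 2 follows from (4) and the quasi-locality of $U$. Part 4 is Proposition 6. ∎
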